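\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{nt}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\vv}{\mathfrak v}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\ff}{\mathcal F}
\newcommand{\ve}{\varepsilon}
\newcommand{\Tor}{\operatorname{Tor}}

\begin{document}

\title{Borel characteristic classes of foliations and Gelfand-Fuks homology over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a real characteristic class of smooth foliations of codimension $n$ can be given by a Borel cocycle if and only if it comes from the Gelfand-Fuks cohomology. This holds in all degrees and codimensions. In codimension one it leaves only the Godbillon-Vey class, whose fibre integral is the class of the Bott-Thurston cocycle. We prove also that Borel characteristic classes modulo a prime come from the normal bundle. In the formal setting we show that the integral homology of the group of infinitesimal automorphisms of an affine space coincides in positive degrees with the rational homology of the Lie algebra of vector fields.
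\end{abstract}

\section{Introduction}

This paper is concerned with the question whether the Lie algebra of vector fields accounts for all cocycles of Bott-Thurston type.

\subsection{Bott-Thurston cocycle and Gelfand-Fuks cohomology}

In~\cite{O} D.~V.~Osipov constructed a formal Bott-Thurston cocycle on the group of continuous automorphisms of $A((t))$ and identified its class with the twelfth power of the determinantal class. The proof rests on~\cite[Th.~5.1]{O}: over $\Q$, a central extension of this group by ${\mathbb G}_m$ is determined by its Lie algebra and by its restriction to the automorphisms of $A[[t]]$. In such comparisons of a group with its Lie algebra one differentiates cocycles and divides by integers. We prove two comparison theorems in all degrees. In the first one the cocycles cannot be differentiated, and in the second one the integers are not invertible.

Let $B\Gamma_n$ be Haefliger's classifying space for $C^\infty$-foliations of codimension~$n$, and let $W_n$ be the Lie algebra of formal vector fields in $n$ variables. There is the characteristic homomorphism (see~\cite{BR,BH})
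\begin{equation} \label{char}
H^*(W_n, O(n)) \longrightarrow H^*(B\Gamma_n, \R) .
\end{equation}
For $n=1$ its image is spanned by $1$ and the Godbillon-Vey class. Integrating this class over the fibres of a flat circle bundle, one obtains the class of the Bott-Thurston cocycle.

Are there other characteristic classes of foliations? Taken literally, this question has a positive answer. The Godbillon-Vey number takes all real values~\cite{Th}, so one can compose it with a non-measurable additive map $\R \to \R$; see~\cite{Mo} for further constructions of this kind. Thus some regularity has to be imposed. This was the motivation for the continuous cohomology proposed by R.~Bott and A.~Haefliger, see the survey~\cite{St}. We will impose only Borel measurability.

\subsection{Borel characteristic classes}

Let $\E_n$ be the monoid of smooth embeddings $\R^n \to \R^n$. G.~Segal proved in~\cite{Se} that the classifying space of the discrete monoid $\E_n$ is weakly equivalent to $B\Gamma_n$. Hence, for an Abelian group $A$, {\em every} element of $H^k(B\Gamma_n, A)$ is represented by a cocycle $f : \E_n^k \to A$ of the bar complex. We call the element a {\em Borel class} if $f$ can be chosen Borel measurable with respect to the compact-open $C^\infty$-topology on $\E_n$. No boundedness is required.

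\begin{Th} \label{main}
Let $n \ge 1$ and $k \ge 1$.
\begin{enumerate}
\item The Borel classes in $H^k(B\Gamma_n, \R)$ are exactly the elements of the image of homomorphism~\eqref{char}.
\item Let $A$ be a finite or countable field with the discrete topology. Then every Borel class in $H^k(B\Gamma_n, A)$ comes from $H^k(BO(n), A)$, i.e.\ it is a characteristic class of the normal bundle.
\end{enumerate}
\end{Th}

In particular, the real Borel classes form a finite-dimensional algebra, and in codimension one every real Borel class of positive degree is a multiple of the Godbillon-Vey class. Theorem~\ref{local} below covers also foliations with oriented or trivialized normal bundle.

\subsection{Formal analog over the integers}

For a commutative ring $A$, let $\ff_n(A)$ be the group of automorphisms of the $A$-algebra $A[t_1, \ldots, t_n]$ that are the identity modulo the nilradical of $A$. The group functor $\ff_1$ appears, over $\Q$, in the proof of~\cite[Th.~5.1]{O}. The homology of $\ff_n$ is defined by means of its algebra of distributions, see Section~\ref{formal}. Let $W$ be the Lie algebra of derivations of $\Z[t_1, \ldots, t_n]$.

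\begin{Th} \label{integral}
For every $q > 0$ there is an isomorphism of Abelian groups
$$
H_q(\ff_n, \Z) \simeq H_q(W \otimes \Q, \Q) .
$$
In particular, $H_q(\ff_n, \Z) = 0$ for $0 < q \le 2n$, and $\ff_1$ has the integral homology of the space $K(\Q, 3)$.
\end{Th}

Both Theorem~\ref{integral} and item~2 of Theorem~\ref{main} are in the spirit of the Friedlander-Milnor conjecture on Lie groups made discrete~\cite{Mi}.

\subsection{Earlier work and methods}

For finite-dimensional Lie groups, Borel cohomology was computed by D.~Wigner~\cite{Wi} and by T.~Austin and C.~Moore~\cite{AM}, see also~\cite{WW}. These works use local compactness. Van Est type results for diffeomorphism groups can be found in~\cite{Lo,vE}.

In place of the Haar measure we use measures on a diffeomorphism group that are differentiable along a prescribed compact set of vector fields. The idea of measures that are quasi-invariant under a smoother subgroup is due to E.~T.~Shavgulidze~\cite{Sh}, who constructed them on groups of finite smoothness. We need measures with compact support in the $C^\infty$-topology, and we obtain them as laws of infinite compositions of random flows, with estimates of Nash-Moser type. No such measure is differentiable in all directions, so we do not smooth a cocycle once and for all. We first fix a cycle together with a chain that bounds it in the Lie algebra, and choose the measure afterwards. For discrete coefficients, averaging is replaced by the Lov\'asz local lemma~\cite{EL}.

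The proof of Theorem~\ref{integral} exploits the fact that translations act by inner automorphisms. In this it resembles J.~Mather's proof of acyclicity in~\cite{Ma}.

We do not determine the homotopy type of $B\Gamma_n$, and we do not prove that homomorphism~\eqref{char} is injective. Theorem~\ref{main} says that if $B\Gamma_n$ has homology that the known classes miss, then no Borel cocycle with the above coefficients detects it.

\subsection{Organization of the paper}

In Section~\ref{sec-loc} we reduce Theorem~\ref{main} to Theorem~\ref{local} on local cocycles. In Section~\ref{sec-meas} we construct differentiable measures. In Sections~\ref{sec-real} and~\ref{sec-discr} we prove Theorem~\ref{local} for real and for discrete coefficients. In Section~\ref{formal}, which is independent of the others, we prove Theorem~\ref{integral}.

\section{Local cocycles} \label{sec-loc}

\subsection{Notation and definition}

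We fix $k \ge 1$ and a closed subgroup $K \subset O(n)$ with Lie algebra $\mathfrak k$. Let $M = \R^n \cup \{\infty\}$ be the round sphere, on which $K$ acts by isometries. Let $G = {\rm Diff}(M)$ with the $C^\infty$-topology.

By $\vv$ and $\g$ we denote the Fr\'echet Lie algebras of smooth vector fields on $M$ and on $\R^n$. The sign of the bracket is chosen so that for a smooth map $\gamma$ to $G$ the $\vv$-valued form $\gamma^{-1} d\gamma$ satisfies the Maurer-Cartan equation. We recall that the continuous cohomology $H^*(\g, K)$ is isomorphic to $H^*(W_n, K)$ and is finite-dimensional, see~\cite{BS} and~\cite[Ch.~2]{Fu}.

For $r > 0$ we put
$$
U_r = \{ g \in G \mid \max\nolimits_p {\rm dist}(g(p), \kappa(p)) < r \ \mbox{ for some } \kappa \in K \} .
$$
Then $U_r^{-1} = K U_r K = U_r$ and $U_r U_s \subset U_{r+s}$. If $N \subset \R^n$ is a closed ball with center $0$, then $N(r)$ denotes its closed $r$-neighbourhood in $M$. Elements of $U_s$ map $N(r)$ into $N(r+s)$.

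\begin{defin}
A local $k$-cocycle with values in $A$ consists of a ball $N$, a number $\delta > 0$ and an $A$-valued function $c(g_0, \ldots, g_k)$, defined when all $g_i^{-1} g_j$ belong to $U_\delta$, such that, whenever all the terms are defined,
\begin{itemize}
\item[(a)] $c(g g_0, \ldots, g g_k) = c(g_0, \ldots, g_k)$ for $g \in G$;
\item[(b)] $c(g_0, \ldots, g_k) = c(g'_0, \ldots, g'_k)$ if $g_i|_N = g'_i|_N$ for all $i$;
\item[(c)] $\sum_i (-1)^i c(g_0, \ldots, \widehat{g_i}, \ldots, g_{k+1}) = 0$.
\end{itemize}
\end{defin}

Decreasing $\delta$, we will assume that $N(4\delta) \subset \R^n$. We put $\ve = \delta / (2k+8)$.

\subsection{Characteristic class of a local cocycle} \label{class}

By a {\em foliated bundle} $F$ over a manifold $B$ we mean a principal $K$-bundle $Q \to B$ together with a $K$-equivariant $\g$-valued $1$-form $\theta$ on $Q$ that satisfies the Maurer-Cartan equation and restricts to the Maurer-Cartan form of $K$ on the fibres. Any $\beta \in H^k(\g, K)$ gives the class $\beta(F) = [\beta(\theta)] \in H^k(B, \R)$.

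A foliation on $B$ whose normal bundle is reduced to a principal $K$-bundle $Q$ defines a foliated bundle. Namely, a family of small transversal discs gives a map $Q \times \R^n \to B$, and the inverse image of the foliation has the equation $du = -\theta(u)$, $u \in \R^n$. For $K = O(n)$ the classes $\beta(F)$ are those given by~\eqref{char}.

A {\em chart} over $V \subset B$ is a smooth map $\gamma : Q|_V \to U_{\ve/4}$ such that $\gamma(q\kappa) = \gamma(q)\kappa$ for $\kappa \in K$ and $\gamma^{-1} d\gamma = \theta$ on $N(3\delta)$. A chart exists near every point: one takes the holonomy along a local section of $Q$, which is close to the identity on $N(4\delta)$, and cuts it off. By uniqueness for the equation $du = -\theta(u)$, near a common point of their domains any two charts satisfy
\begin{equation} \label{change}
\gamma'(q) = a \, \gamma(q) \quad \mbox{on } N(2\delta)
\end{equation}
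with a constant $a \in G$.

Let $Y$ be a finite subcomplex of a smooth triangulation of $B$. We fix finitely many charts, restricted to compact sets whose interiors cover $Y$. We subdivide $Y$ so that every simplex lies in one of these sets, and any two charts defined on a simplex satisfy~\eqref{change} on it.

A {\em marked point} is a pair $(q, y) \in Q \times U_{(k+2)\ve}$. Let $\widetilde Y$ be the simplicial set of tuples of marked points that lie over a common closed simplex of $Y$. The part of $\widetilde Y$ over a closed simplex is contractible. Therefore $\widetilde Y$ and $Y$ have the same cohomology, and the isomorphism is induced by any augmentation-preserving chain map that sends each simplex of $Y$ to a chain lying over it. The expression
\begin{equation} \label{value}
c \, (\gamma(q_0) y_0, \ldots, \gamma(q_k) y_k)
\end{equation}
does not depend on the chart $\gamma$, by (a), (b) and~\eqref{change}. It is a cocycle on $\widetilde Y$, and its class is compatible with subdivision and with restriction to subcomplexes. For a field $A$ we obtain in this way a class $c(F) \in H^k(B, A)$. To compute it on $Y$ one may choose any marked point over each vertex.

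\begin{Th} \label{local}
Let $c$ be a Borel local $k$-cocycle with values in $A$.
\begin{enumerate}
\item If $A = \R$, then there is $\beta \in H^k(W_n, K)$ such that $c(F) = \beta(F)$ for all foliated bundles $F$.
\item If $A$ is a finite or countable discrete field, then there is $\alpha \in H^k(BK, A)$ such that $c(F) = \alpha(Q)$ for all foliated bundles $F = (Q, \theta)$.
\end{enumerate}
\end{Th}

\subsection{Deduction of Theorem~\ref{main}}

Let $K = O(n)$, and let $f$ be a Borel $k$-cocycle on $\E_n$. For $0 \le j \le k+1$ we choose an $O(n)$-equivariant diffeomorphism $\iota_j$ from $\R^n$ onto the open ball of radius $j+1$. Let $N$ be the ball of radius $k+2$. We take $\delta$ so small that elements of $U_\delta$ map the image of $\iota_{j-1}$ into the image of $\iota_j$.

For a tuple $(g_i)$ with $g_i^{-1} g_j \in U_\delta$ and a non-empty set $S$ of indices we put $u_S = g_{\min S} \circ \iota_{|S|-1}$. The elements $u_{S'}^{-1} u_S$, where $S \subset S'$, form a functor from the poset of faces of a simplex to $\E_n$. Let $c(g_0, \ldots, g_k)$ be the value of $f$ on the image of the barycentric subdivision of the $k$-simplex. Since subdivision is a chain map, $c$ is a Borel local cocycle.

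For a foliation and a fine triangulation these functors glue together. The resulting functor attaches a transversal disc to each simplex and a holonomy embedding to each inclusion of simplices, so its realization is the classifying map to $B\E_n \simeq B\Gamma_n$. Thus $c(F)$ is the characteristic class defined by $f$. Every Haefliger structure on a finite complex is induced from a foliation. Hence a class on $B\Gamma_n$ with coefficients in a field is determined by its values on foliations, and Theorem~\ref{local} shows that Borel classes have the form stated in Theorem~\ref{main}.

The converse in item~1 is the classical integration of invariant forms, cf.~\cite{B,Lo}. A relative cocycle $\beta$ is a closed $\E_n$-invariant form on the quotient by $O(n)$ of a bundle of frames of finite order on $\R^n$. This quotient is diffeomorphic to a vector space. Starting from its origin, we define the simplex $\sigma(e_1, \ldots, e_k)$ inductively as the cone from the origin over $e_1 \sigma(e_2, \ldots, e_k)$. The integral of $\beta$ over this simplex is a continuous cocycle that represents the image of $\beta$ under~\eqref{char}.

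\section{Differentiable measures on the diffeomorphism group} \label{sec-meas}

\subsection{Definition and existence}

Measures on $G$ will be finite signed Borel measures with compact support. We equip them with the total variation norm, and write $g\mu$ for the left translate of $\mu$. A {\em test function} is a function $\psi(g) = f(g(p_1), \ldots, g(p_l))$, where $p_i \in M$ and $f \in C^\infty(M^l)$. By the Stone-Weierstrass theorem, test functions are dense among continuous functions on any compact subset of $G$. For $X \in \vv$ we put $(X\psi)(g) = \frac{d}{dt} \psi(\exp(tX) g)|_{t=0}$.

\begin{defin}
Let $\X \subset \vv$ be compact. A probability measure $\mu$ is differentiable along $\X$ if for every $X \in \X$ there is a measure $X\mu$, absolutely continuous with respect to $\mu$, such that
$$
\int X\psi \, d\mu = \int \psi \, d(X\mu)
$$
for all test functions $\psi$, and the map $X \mapsto X\mu$ is continuous on $\X$.
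\end{defin}

The measure $X\mu$ is unique, so the map $X \mapsto X\mu$ extends linearly to the span of $\X$.

\begin{prop} \label{exist}
For any compact $\X \subset \vv$ and any $r > 0$ there is a probability measure with compact support in $U_r$ that is differentiable along $\X$ and invariant under left translations by $K$.
\end{prop}

\begin{proof}
We may suppose that $\X$ is $K$-invariant. If $\mu$ is differentiable along $\X$, then so is $\int_K \kappa\mu \, d\kappa$, with derivative $\int_K \kappa((\kappa^* X)\mu) \, d\kappa$. So we can ignore the invariance.

{\em Step 1. Estimates for flows.}
Let $\Lambda = (1 + \nabla^* \nabla)^{1/2}$, $\|Z\|_s = \|\Lambda^s Z\|_{L^2}$ and $m = n+2$. Let $\varphi_u$, $0 \le u \le 1$, be the flow of a field $\eta$ with $\|\eta\|_{m+2} \le 1$. The field $Z_u = \varphi_u^* Z$ satisfies $\partial_u Z_u = L_\eta Z_u$. By Moser's product and commutator inequalities (see~\cite[Ch.~13, \S~3]{Ta}), the rate of growth of the $H^s$-norm of $Z_u$, taken with covariant derivatives, is at most a constant times $\|\eta\|_{C^1} \|Z_u\|_s + \|\eta\|_{s+1} \|Z_u\|_{C^1}$. Gronwall's lemma, applied first for $s=m$, gives for all integers $s \ge m$
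\begin{equation} \label{tame}
\|\varphi_u^* Z\|_s \le C_s (\|Z\|_s + \|\eta\|_{s+1} \|Z\|_m) .
\end{equation}
Since $\varphi_u^* Z - Z = \int_0^u \varphi_v^* L_\eta Z \, dv$, we obtain for $l = m, \, m+1$
\begin{equation} \label{tame2}
\|\varphi_u^* Z - Z\|_l \le C \|\eta\|_{l+1} \|Z\|_{l+1} .
\end{equation}

{\em Step 2. The measure.}
We put $\lambda_j = 2^{j^2}$, $e = m+n+5$ and $b = e+m+2$. Let $P_j$ be the spectral projector onto the sum $V_j$ of the eigenspaces of $\Lambda$ with eigenvalues at most $\lambda_j$. We have $\dim V_j \le C\lambda_j^n$.

Let $(a_j)_{j \ge j_0}$ be a non-decreasing sequence of integers with $a_j \ge b$ and $a_j \to \infty$. It will be chosen in Step~3. Taking a product of rescaled copies of one bump function, we obtain a smooth probability density $\rho_j$ on $V_j$, supported in the ball $\|\eta\|_0 \le \lambda_j^{-a_j}$, such that
\begin{equation} \label{dens}
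\|\partial_\xi \rho_j\|_{L^1} \le C \lambda_j^{n + a_j} \|\xi\|_0 , \qquad \xi \in V_j .
\end{equation}
Let $\eta_j$ be independent random fields with densities $\rho_j$, and let $w_j = \exp(\eta_j)$. Since $\|\eta_j\|_s \le \lambda_j^{s - a_j}$, the series $\sum \|\eta_j\|_s$ converges uniformly for every $s$. Hence the product $w = w_{j_0} w_{j_0+1} \cdots$ converges in $G$ and depends continuously on $(\eta_j)$. Its law $\mu$ has compact support. We fix $j_0$ so large that this support lies in $U_r$ for every admissible sequence $(a_j)$.

For $X \in \X$ we define $X_{j_0} = X$ and
$$
\xi_j = P_j X_j , \qquad X_{j+1} = \varphi_1^* X_j - \int_0^1 \varphi_u^* \xi_j \, du ,
$$
where $\varphi_u$ is the flow of $\eta_j$. The fields $X_j$ and $\xi_j$ depend only on $X$ and on the $\eta_i$ with $i < j$. By variation of constants, to the first order in $t$ we have
\begin{equation} \label{push}
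\exp(tX_j) \exp(\eta_j) = \exp(\eta_j + t\xi_j) \exp(tX_{j+1}) .
\end{equation}

{\em Step 3. Decay of $X_j$.}
From~\eqref{tame} and~\eqref{tame2} we obtain, for $l = m, \, m+1$ and $s \ge l$,
\begin{gather}
\|X_{j+1}\|_s \le 2C_s \big( \|X_j\|_s + \lambda_j^{s+1-a_j} \|X_j\|_m \big) , \label{high} \\
\|X_{j+1}\|_l \le \lambda_j^{l-s} \|X_j\|_s + C \lambda_j^{l+1-a_j} \|X_j\|_{l+1} . \label{low}
\end{gather}
We write $u_j \prec v_j$ if $u_j \le C^j v_j$ with $C$ independent of $j$, of $X \in \X$, of $(\eta_j)$ and of $(a_j)$. We note that $\lambda_{j+1} \prec \lambda_j$, and $C^j = o(\lambda_j)$ for any $C$.

Inequality~\eqref{high} with $s = b-1$ gives $\|X_j\|_{b-1} \prec 1$. Then~\eqref{low} with $l = m+1$ and $s = b-1$ gives
\begin{equation} \label{first}
\|X_j\|_{m+1} \prec \lambda_j^{-e} .
\end{equation}
Now we fix $a$ and $J$, consider only sequences with $a_j \ge a$ for $j \ge J$, and allow the constants to depend on $a$ and $J$. For $s = a+e-1$, inequalities~\eqref{high} and~\eqref{first} give $\|X_j\|_s \prec 1$. Then~\eqref{low} with $l = m$ gives
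$$
\|X_j\|_m \prec \lambda_j^{m+1-a-e} = \lambda_j^{-a-n-4} .
$$
So there is $J'(a, J)$ such that $\|X_j\|_0 \le \lambda_j^{-a-n-3}$ for $j \ge J'(a, J)$.

We put $J_b = j_0$, $J_{a+1} = 1 + \max(J_a, J'(a, J_a))$, and $a_j = a$ for $J_a \le j < J_{a+1}$. With this choice $\|X_j\|_0 \le \lambda_j^{-a_j-n-2}$ for $j \ge J_{b+1}$. By~\eqref{dens}, for these $j$
\begin{equation} \label{sum}
\|\partial_{\xi_j} \rho_j\|_{L^1} \le C \lambda_j^{-2} .
\end{equation}

{\em Step 4. Integration by parts.}
For a test function $\psi$, formula~\eqref{push} gives
$$
(X\psi)(w) = \sum_{j \le J} \partial_{\xi_j} (\psi(w)) + O(\|X_{J+1}\|_{C^0}) ,
$$
where $\partial_{\xi_j}$ acts on the variable $\eta_j$. The remainder tends to zero uniformly by~\eqref{first}. Since $\xi_j$ does not depend on $\eta_j$, integration by parts yields
$$
{\mathbf E} \, (X\psi)(w) = {\mathbf E} \, \big( \psi(w) R_X \big) , \qquad R_X = -\sum_j (\partial_{\xi_j} \rho_j / \rho_j)(\eta_j) ,
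$$
where $\mathbf E$ is the expectation. By~\eqref{sum} this series converges in $L^1$ uniformly in $X \in \X$, and its terms are continuous in $X$. We take for $X\mu$ the image under $w$ of the measure with density $R_X$.
\end{proof}

\subsection{Translates of differentiable measures}

\begin{lemma} \label{C1}
Let $\mu$ be differentiable along $\X$. Let $g(t)$ be a smooth map from a cube or a simplex to $G$ such that $g^{-1} \partial_i g \in \X$ for all $i$. Then the map $t \mapsto g(t)\mu$ is of class $C^1$, with partial derivatives $g \, ((g^{-1} \partial_i g)\mu)$.
\end{lemma}

\begin{proof}
Left translates of test functions are test functions. Therefore along a segment, with $X_u = g_u^{-1} \dot g_u$, the equality
\begin{equation} \label{NL}
g_1\mu - g_0\mu = \int_0^1 g_u(X_u\mu) \, du
\end{equation}
holds on test functions. Hence $g(t)\mu$ is continuous in $t$. Then $g(t)(f\mu)$ is continuous in $t$ for any bounded continuous function $f$ on $G$, and by approximation for any $f \in L^1(\mu)$. So the measures $g((g^{-1}\partial_i g)\mu)$ depend continuously on $t$, and~\eqref{NL} proves the lemma.
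\end{proof}

\begin{lemma} \label{cont}
For any compact $\K \subset G$ there is a probability measure $\mu$ with support in $U_\ve$ such that $g \mapsto g\mu$ is continuous on $\K$.

Let $y_0, \ldots, y_k$ be independent with this law, and let $f$ be a Borel function from $G^{k+1}$ to a countable discrete set. Then the probability that
$$
f(g_0 y_0, \ldots, g_k y_k) \ne f(g'_0 y_0, \ldots, g'_k y_k) , \qquad g_i, g'_i \in \K ,
$$
tends to zero uniformly when the distances between $g_i$ and $g_i'$ tend to zero.
\end{lemma}

\begin{proof}
For close $g, g' \in \K$ we write $g^{-1}g'(p) = \exp_p Z(p)$ with the Riemannian exponential map, and we join $g$ to $g'$ by the path $g_u(p) = g(\exp_p uZ(p))$. The fields $X_u$ for all these paths lie in one compact set $\X$, and they tend to zero as $g' \to g$. The first statement follows from Proposition~\ref{exist} and~\eqref{NL}.

For the second statement, by compactness it is enough to fix $(g_i)$. By Lusin's theorem, $f$ is uniformly continuous on a compact set that contains $(g_i y_i)$ with probability greater than $1 - \tau$, for a given $\tau > 0$. For $(g_i')$ close to $(g_i)$ this set contains $(g'_i y_i)$ with probability greater than $1 - 2\tau$, and the two points are uniformly close. So the two values of $f$ differ with probability less than $3\tau$.
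\end{proof}

\section{Real coefficients} \label{sec-real}

In this section $c$ is a real Borel local $k$-cocycle.

\subsection{Reduction to a bounded cocycle}

Let $\K \subset U_\ve$ be compact, with $1 \in \K = \K^{-1}$. We call $(g_i)$ a {\em $\K$-tuple} if all $g_i^{-1} g_j$ belong to $\K$.

\begin{prop} \label{bounded}
There is a bounded alternating Borel function $c'$ on $\K$-tuples $(g_0, \ldots, g_k)$ with the following properties.
\begin{enumerate}
\item It satisfies (a), (b) and (c), with $N$ replaced by $N(\delta)$.
\item Suppose that marked points $(q_v, y_v)$ with $y_v \in U_\ve$ are chosen over the vertices of $Y$, and that all the resulting tuples in~\eqref{value} are $\K$-tuples. Then formula~\eqref{value} with $c'$ in place of $c$ represents $c(F)$ on $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
We take $\mu$ from Lemma~\ref{cont} for the set $\K^k$ of products of $k$ elements of~$\K$. For $0 \le j \le k$ let $\nu_j = \sum_{i \ge 1} 2^{-i} h_{j,i} \mu$, where the sequence $(h_{j,i})_i$ is dense in $\K^{k-j}$.

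The measures $h\mu$ with $h \in \K^{k-j+1}$ form a compact subset of $L^1(\nu_{j-1})$. So the densities of $h\nu_j$, $h \in \K$, with respect to $\nu_{j-1}$ are uniformly integrable, and the same is true for Cartesian powers. Therefore, starting from $\alpha_k = 1/2$, we can choose $\alpha_{k-1}, \ldots, \alpha_0 > 0$ such that for Borel sets $S$ and $h \in \K$
\begin{equation} \label{alpha}
\nu_{j-1}^{\otimes (k-j+1)}(S) \le \alpha_{j-1} \quad \Longrightarrow \quad (h\nu_j)^{\otimes (k-j+1)}(S) \le \frac{\alpha_j}{2 \, (j+1)!} .
\end{equation}
Then we choose $T$ such that $\nu_0^{\otimes (k+1)} \{ |c| > T \} \le \alpha_0/2$.

To each face $\sigma = (g_0, \ldots, g_j)$, $j \le k$, of a $\K$-tuple we attach a random barycenter $b_\sigma = g_0 x_\sigma$ by induction on $j$. We require that for every full flag of faces $\sigma_0 \subset \ldots \subset \sigma_j = \sigma$
\begin{equation} \label{good}
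\nu_j^{\otimes (k-j)} \big\{ (x_{j+1}, \ldots, x_k) \, : \, |c(b_{\sigma_0}, \ldots, b_{\sigma_j}, g_0 x_{j+1}, \ldots, g_0 x_k)| > T \big\} \le \alpha_j .
\end{equation}
All the measures $\nu_j$ are supported in $U_{(k+1)\ve}$, so these values of $c$ are defined.

Suppose that the barycenters of the proper faces of $\sigma$ are chosen. Let $g'$ be the first vertex of $\sigma_{j-1}$. By~\eqref{alpha} with $h = g'^{-1} g_0$, the $\nu_j$-average over $x_\sigma$ of the left hand side of~\eqref{good} is at most $\alpha_j / (2(j+1)!)$. For $j = 0$ this holds by the choice of $T$. There are $(j+1)!$ flags. Hence, by Markov's inequality, the set of $x_\sigma$ that satisfy all conditions~\eqref{good} has $\nu_j$-measure at least $1/2$. We choose $x_\sigma$ according to $\nu_j$ conditioned on this set, independently for different faces of dimension $j$.

Let $c'(g_0, \ldots, g_k)$ be the expectation of the value of $c$ on the barycentric subdivision $\sum \pm (b_{\sigma_0}, \ldots, b_{\sigma_k})$. This is a Borel function, because all the conditional laws are Borel kernels. By~\eqref{good} for $j = k$ we have $|c'| \le (k+1)! \, T$.

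The joint law of the $x_\sigma$ is unchanged by left translation of the tuple. It depends only on the restrictions of the $g_i$ to $N(\delta)$, since elements of $U_{(k+1)\ve}$ map $N$ into $N(\delta)$. This gives (a) and (b). The subdivided boundary of a $(k+1)$-simplex is a cycle in the full simplex on its barycenters, so $c$ vanishes on it. This gives (c).

For item~2 we order the vertices of $Y$ and choose $x_\sigma$ as above for all simplices of dimension at most $k$. The law of this choice does not depend on the charts. Every outcome defines a chain map to $\widetilde Y$, in which the barycenter of a simplex with first vertex $v$ goes to $(q_v, y_v x_\sigma)$. So for a $k$-cycle $z$ every outcome gives the value $c(F)(z)$, and hence so does the expectation.

Finally we replace $c'$ by its alternation, which preserves all these properties.
\end{proof}

\subsection{Boundaries in the Lie algebra}

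Let $\g^{\widehat\otimes k}$ be the completed projective tensor power. We put
$$
\partial(X_0 \otimes \ldots \otimes X_k) = \sum_{i<j} (-1)^{i+j} [X_i, X_j] \otimes X_0 \otimes \ldots \widehat{X_i} \ldots \widehat{X_j} \ldots \otimes X_k .
$$
Let $\pi$ be a continuous $K$-equivariant projector on $\g$ with kernel $\mathfrak k$. Let $\Pi$ be the projector on $\g^{\widehat\otimes k}$ obtained from $\pi^{\otimes k}$ by alternation and averaging over $K$. The dual of its image $C_k$ is the space of continuous cochains of $\g$ relative to~$K$. The transpose of $\Pi\partial : C_{k+1} \to C_k$ is the differential $d$.

\begin{lemma} \label{closed}
If all relative $k$-cocycles vanish on $Z \in \g^{\widehat\otimes k}$, then $\Pi Z = \Pi \partial Z'$ for some
$$
Z' = \sum_l r_l \, X_{l,0} \otimes \ldots \otimes X_{l,k} ,
$$
where $\sum |r_l| < \infty$ and all $X_{l,i}$ lie in a compact subset of $\g$.
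\end{lemma}

\begin{proof}
The spaces $C_k$ are nuclear Fr\'echet spaces. The image of $d$ has finite codimension in the closed subspace of cocycles, so it is closed by the open mapping theorem for duals of such spaces. By the closed range theorem, $\Pi\partial$ has closed image. By the Hahn-Banach theorem this image contains $\Pi Z$. Any element of a completed projective tensor product of Fr\'echet spaces has the stated form, see~\cite[Th.~45.1]{Tr}.
\end{proof}

\subsection{Proof of item 1 of Theorem~\ref{local}}

It is enough to prove the following statement:
\begin{center}
{\em if $z$ is a real $k$-cycle and $\beta(F)(z) = 0$ for all $\beta \in H^k(\g, K)$, then $c(F)(z) = 0$.}
\end{center}
Indeed, the base may be disconnected. So the statement says that on the space of linear combinations of pairs $(F, z)$ the functional $c$ vanishes on the common kernel of finitely many functionals $\beta$. Then it is their linear combination.

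{\em Step 1. Choice of the measure.}
We write $z = \sum r_\sigma \sigma$ on a complex $Y$ as in Section~\ref{class}, and we choose smooth liftings $\tilde\sigma : \Delta^k \to Q$. We put
$$
Z = \sum_\sigma r_\sigma \int_{\Delta^k} \theta(\partial_1 \tilde\sigma) \otimes \ldots \otimes \theta(\partial_k \tilde\sigma) \, dt .
$$
Then $\beta(Z) = \beta(F)(z) = 0$ for all relative cocycles $\beta$. We take $Z'$ from Lemma~\ref{closed}. Let $\X_0 \subset \g$ be a compact set that contains all the tensor factors in the expressions for $Z$, $Z'$, $\partial Z'$, $\Pi Z$ and $\Pi\partial Z'$.

Let $\chi$ be a $K$-invariant function with compact support in $\R^n$ that equals $1$ near $N(3\delta)$. We consider the maps
$$
g_l(t) = \exp(t_0 \chi X_{l,0}) \cdots \exp(t_k \chi X_{l,k}) , \qquad t \in [0, \tau]^{k+1} .
$$
For small $\tau$ there is a compact set ${\mathcal T} \subset U_{\ve/4}$ that contains $K$ and the images of the charts and of all $g_l$.

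We choose a compact convex symmetric $K$-invariant set $\X \subset \vv$ that contains
\begin{itemize}
\item a basis of $\mathfrak k$, and the fields $\chi X$ and $P_j(\chi X)$ for all $X \in \X_0$ and all $j$;
\item the components of $\tilde\sigma^*(\gamma^{-1} d\gamma)$ for the charts $\gamma$ defined on $\sigma$;
\item the components of all the forms $g_l^{-1} dg_l$ and their first partial derivatives.
\end{itemize}
This is possible, since the projectors $P_j$ converge to the identity uniformly on compact subsets of $\vv$. Let $\nu$ be a $K$-invariant measure from Proposition~\ref{exist} for $\X$, with support in $U_{\ve/4}$. We put $\K_0 = {\mathcal T} \cdot {\rm supp} \, \nu$ and apply Proposition~\ref{bounded} to $\K = \K_0^{-1} \K_0$.

{\em Step 2. A multilinear form on vector fields.}
For measures $m_i$ on $\K_0$ we put
$$
\Phi(m_0, \ldots, m_k) = \int c' \, d(m_0 \otimes \ldots \otimes m_k) .
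$$
This is a bounded alternating form. By (c) it vanishes when all $m_i$ have total mass zero. Hence, for measures $v_i$ of total mass zero, the number
$$
\Omega(v_1, \ldots, v_k) = k! \, \Phi(m, v_1, \ldots, v_k)
$$
does not depend on the probability measure $m$. We regard $\Omega$ as a constant $k$-form on the affine space of measures of mass $1$ on $\K_0$. Its integral over the affine simplex with vertices $m_0, \ldots, m_k$ equals $\Phi(m_0, \ldots, m_k)$. Stokes' formula holds for its inverse images under $C^1$-maps, as one sees by polynomial approximation.

On the span of $\X$ we define
$$
\omega(X_1, \ldots, X_k) = \Omega(X_1\nu, \ldots, X_k\nu) .
$$
This form is alternating, $K$-invariant and continuous on $\X^k$. It vanishes if one of the arguments lies in $\mathfrak k$, since $\nu$ is $K$-invariant. It vanishes also if one of the arguments $X$ is zero on $N(2\delta)$. Indeed, $X\nu$ then annihilates the test functions with $p_i \in N(\delta)$. So its image under restriction to $N(\delta)$ is zero, while $c'$ on $\K_0^{k+1}$ is a Borel function of these restrictions.

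If $g(t)$ is a smooth map to $\mathcal T$ as in Lemma~\ref{C1}, then by that lemma and (a)
\begin{equation} \label{pull}
(g\nu)^* \Omega = \omega(g^{-1} dg) .
\end{equation}
For a sum or an integral $S$ of decomposable tensors with factors in $\X_0$, we write $\omega(\chi S)$ for the result of applying $\omega \circ \chi^{\otimes k}$ term by term.

{\em Step 3. We prove that $c(F)(z) = \omega(\chi Z)$.}
In a chart $\gamma$ we put $m(x) = \gamma(q)\nu$, where $q$ is any point of $Q$ over $x$. We apply item~2 of Proposition~\ref{bounded} to independent $y_v$ with law $\nu$ and take the expectation. This gives
$$
c(F)(z) = \sum_{\sigma = (v_0, \ldots, v_k)} r_\sigma \, \Phi(m(v_0), \ldots, m(v_k)) .
$$
On each simplex the map $m$ is of class $C^1$. We join it by the linear homotopy to the affine map with the same values at the vertices. The numbers $\Phi(m(x_0), \ldots, m(x_k))$ do not depend on the chart, by~\eqref{change}, and they determine the inverse image of $\Omega$ under the homotopy. So the contributions of the $(k-1)$-dimensional faces cancel on the cycle $z$. By Stokes' formula and~\eqref{pull},
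$$
c(F)(z) = \sum_\sigma r_\sigma \int_{\tilde\sigma} \omega(\gamma^{-1} d\gamma) = \omega(\chi Z) ,
$$
because $\gamma^{-1} d\gamma = \chi\theta$ on $N(2\delta)$.

{\em Step 4. We prove that $\omega(\chi Z) = 0$.}
By~\eqref{pull} and Stokes' formula, the form $\omega(g_l^{-1} dg_l)$ has zero integral over the boundary of every cube. This form is of class $C^1$, since the difference quotients of the components of $g_l^{-1} dg_l$ lie in the convex set $\X$. So it is closed. At $t = 0$ the Maurer-Cartan equation gives
$$
\omega\big(\partial(\chi X_{l,0} \otimes \ldots \otimes \chi X_{l,k})\big) = 0 .
$$
We have $[\chi X, \chi X'] = \chi[X, X']$ on $N(2\delta)$. Therefore $\omega(\chi \partial Z') = 0$.

By the properties of $\omega$ from Step~2,
$$
\omega(\chi Z) = \omega(\chi \Pi Z) , \qquad \omega(\chi \partial Z') = \omega(\chi \Pi \partial Z') .
$$
We apply the continuous operator $(P_j \chi)^{\otimes k}$ to the equality $\Pi Z = \Pi\partial Z'$. The result is an equality in the tensor power of the finite-dimensional space $V_j \cap {\rm span} \, \X$, so we can apply $\omega$ to it. Letting $j \to \infty$ and using the continuity of $\omega$ on $\X^k$, we obtain $\omega(\chi \Pi Z) = \omega(\chi \Pi \partial Z')$. Hence $c(F)(z) = 0$. \qed

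\section{Discrete coefficients} \label{sec-discr}

We prove item~2 of Theorem~\ref{local}. By the same linear algebra as above, it is enough to show that $c(F)(z) = 0$ for any cycle $z$ on $Y$ whose image in $H_k(BK, A)$ is zero. For such a cycle there is a finite complex $Y' \supset Y$ such that $Q|_Y$ extends to $Y'$ and $z$ is a boundary in $Y'$.

To the charts from Section~\ref{class}, restricted to $Y$, we add finitely many continuous trivializations $\gamma : Q|_V \to K$ over compact sets $V$ whose interiors cover $Y'$. We call them charts as well. On the intersection of their domains any two charts satisfy $\gamma'(q) = a(x)\gamma(q)$, where $q$ lies over $x$ and $a$ is a continuous map to $G$. Let $\K \subset U_\ve$ be the compact set of all elements $a(x')^{-1}\gamma'(q)$, where $x'$ and $q$ vary independently. Let $\mu$ be given by Lemma~\ref{cont} for $\K$.

We consider the edgewise subdivisions of $Y'$, see~\cite{EG}. Their mesh tends to zero, and the number of simplices at a vertex stays bounded. Over each vertex $v$ we choose $q_v \in Q$, and we take independent random elements $y_v$ with law $\mu$. We call a $k$-simplex $(v_0, \ldots, v_k)$ {\em bad} if two charts defined on it give different values of~\eqref{value}.

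By (a), the value in the chart $\gamma'$ is the value of $c$ on the tuple
$$
\big( a(v_0)^{-1} a(v_i) \, \gamma(q_{v_i}) \, y_{v_i} \big)_{0 \le i \le k} .
$$
The elements $a(v_0)^{-1} a(v_i)$ tend to $1$ uniformly with the mesh. So, by Lemma~\ref{cont}, the probability that a given simplex is bad tends to zero uniformly. This event depends only on the $y_v$ at the vertices of the simplex. Hence it is independent of the family of all the other such events except at most $D$ of them, where $D \ge 1$ does not depend on the subdivision.

The Lov\'asz local lemma~\cite{EL} states that if such events have probability at most $1/(4D)$ each, then with positive probability none of them occurs. Thus for a fine subdivision there is a choice of $y_v$ without bad simplices. For this choice formula~\eqref{value} defines a cochain on $Y'$. It is a cocycle, because every $(k+1)$-simplex lies in a chart. Its restriction to $Y$ represents $c(F)$. Therefore $c(F)(z) = 0$. \qed

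\section{Integral homology of the formal group} \label{formal}

\subsection{Algebra of distributions}

An element of $\ff_n(A)$ has the form $t \mapsto t + f(t)$, where $f \in W \otimes A$ has nilpotent coefficients. The functions on the ind-scheme $\ff_n$ are the formal series in these coefficients. The continuous dual of the algebra of functions is the Hopf algebra $D$ of distributions. As an Abelian group it is free:
$$
D = \bigoplus_{j \ge 0} \Gamma^j W , \qquad \Gamma^j W = (W^{\otimes j})^{S_j} .
$$
We put $H_q(\ff_n, \Z) = \Tor_q^D(\Z, \Z)$. This is the homology of the bar complex $D^{\otimes \bullet}$. For a ring $R$, the complex ${\rm Hom}(D^{\otimes \bullet}, R)$ is the cochain complex of the group functor $\ff_n$ over $R$ with coefficients in ${\mathbb G}_a$, as defined in~\cite[\S~2.3.1]{O}.

By Cartier's theorem, $D \otimes \Q$ is the enveloping algebra of $W \otimes \Q$. So to obtain the isomorphism in Theorem~\ref{integral} we have to prove that the bar complex is acyclic in positive degrees modulo every prime $p$. From now on $D$ and $W$ denote the reductions modulo $p$.

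\subsection{Homology of translations}

Let $E \subset D$ be the algebra of distributions of the formal group of translations of the variable $t_1$. It has the basis of divided powers $\partial^{[i]}$, $i \ge 0$. Conjugation by a translation sends $t + f(t)$ to $t + f(t_1 + a, t_2, \ldots, t_n)$. This action is linear in $f$. Hence the adjoint action of $E$ on $D$ is the natural action on each $\Gamma^j W$.

\begin{lemma} \label{transl}
Let $L = \Gamma^{j_1} W \otimes \ldots \otimes \Gamma^{j_q} W$, where $j = j_1 + \ldots + j_q \ge 1$. Then $\Tor_i^E(\F_p, L) = 0$ for all $i \ge 0$.
\end{lemma}

\begin{proof}
The module $L$ is the union of its finite-dimensional submodules. The algebra $E$ is the union of the subalgebras $E_r$ spanned by $\partial^{[l]}$ with $l < p^r$. So a given class comes from some $\zeta \in \Tor_i^{E_r}(\F_p, L_0)$, where $L_0 \subset L$ is a finite-dimensional submodule. Increasing $r$, we may suppose that $\partial^{[l]} L_0 = 0$ for $l \ge p^r$. As an algebra, $E = E_r \otimes E'$, where $E'$ is spanned by $\partial^{[l]}$ with $l$ divisible by $p^r$.

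Let $x_1, \ldots, x_j$ be the copies of the variable $t_1$ in the factors of $W^{\otimes j}$. Let $S$ be the ring of symmetric polynomials in $x_1^{p^r}, \ldots, x_j^{p^r}$. The algebra $E_r$ acts trivially on $S$. By the Leibniz rule, the multiplication map
$$
L_0 \otimes S \longrightarrow L
$$
is $E_r \otimes E'$-linear, where $E_r$ acts on the first factor and $E'$ on the second one. By the K\"unneth formula, the given class is the image of
$$
\zeta \otimes [1] \in \Tor_i^{E_r}(\F_p, L_0) \otimes \Tor_0^{E'}(\F_p, S) .
$$
But $1 = \partial^{[j p^r]} (x_1 \cdots x_j)^{p^r}$, and so $[1] = 0$.
\end{proof}

\subsection{Proof of Theorem~\ref{integral}}

We consider the smash product $D \# E$, which is the algebra of distributions of the semidirect product of $\ff_n$ and the group of translations. Its homology is the homology of $E$ with coefficients in the normalized bar complex of $D$. All the terms of positive degree in this complex are direct sums of modules from Lemma~\ref{transl}. Therefore the projection $D \# E \to E$ induces an isomorphism on homology.

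On the other hand, translations act by inner automorphisms. So the map $(g, a) \mapsto (ga, a)$ identifies the semidirect product with the direct product, compatibly with the projection. We obtain that the augmentation
$$
\Tor_*^D(\F_p, \F_p) \otimes \Tor_*^E(\F_p, \F_p) \longrightarrow \Tor_*^E(\F_p, \F_p)
$$
is an isomorphism. Hence $\Tor_q^D(\F_p, \F_p) = 0$ for $q > 0$, which proves the isomorphism in the theorem.

The homology of the Lie algebra of polynomial vector fields over $\Q$ lies in weight zero for the Euler field, so it is dual to the Gelfand-Fuks cohomology of $W_n$. This cohomology vanishes in degrees $1, \ldots, 2n$, and for $n=1$ it is the cohomology of the sphere $S^3$, see~\cite[Ch.~2, \S~2]{Fu}. This gives the remaining statements. \qed

\begin{nt} \em
It follows that $H^q(\ff_n, {\mathbb G}_a) = 0$ for $q > 0$ over every ring of non-zero characteristic. Over $\Z$ we have $H^3(\ff_1, {\mathbb G}_a) = 0$ and $H^4(\ff_1, {\mathbb G}_a) = {\rm Ext}(\Q, \Z)$. Thus every formal cocycle that represents the Godbillon-Vey class has unbounded denominators.
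\end{nt}

\begin{nt} \em
The proof of Lemma~\ref{transl} does not apply to Laurent series, since translations do not act locally finitely on $t^{-1}$. We do not know whether the automorphism group of $A((t))$ has non-zero cohomology of positive degree with coefficients in ${\mathbb G}_a$ in characteristic $p$.
\end{nt}

\begin{thebibliography}{99}

\bibitem{AM} T.~Austin, C.~C.~Moore, {\em Continuity properties of measurable group cohomology.} Math. Ann. 356 (2013), 885--937.

\bibitem{BR} I.~N.~Bernstein, B.~I.~Rozenfeld, {\em Homogeneous spaces of infinite-dimensional Lie algebras and the characteristic classes of foliations.} Uspekhi Mat. Nauk 28 (1973), no.~4, 103--138.

\bibitem{B} R.~Bott, {\em On the characteristic classes of groups of diffeomorphisms.} Enseign. Math. (2) 23 (1977), 209--220.

\bibitem{BH} R.~Bott, A.~Haefliger, {\em On characteristic classes of $\Gamma$-foliations.} Bull. Amer. Math. Soc. 78 (1972), 1039--1044.

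\bibitem{BS} R.~Bott, G.~Segal, {\em The cohomology of the vector fields on a manifold.} Topology 16 (1977), 285--298.

\bibitem{EG} H.~Edelsbrunner, D.~R.~Grayson, {\em Edgewise subdivision of a simplex.} Discrete Comput. Geom. 24 (2000), 707--719.

\bibitem{EL} P.~Erd\H{o}s, L.~Lov\'asz, {\em Problems and results on $3$-chromatic hypergraphs and some related questions.} Infinite and finite sets, Vol.~II, North-Holland, 1975, 609--627.

\bibitem{Fu} D.~B.~Fuks, {\em Cohomology of infinite-dimensional Lie algebras.} Consultants Bureau, New York, 1986.

\bibitem{Lo} M.~V.~Losik, {\em On the continuous cohomology of diffeomorphism groups.} Mosc. Math. J. 10 (2010), 377--397.

\bibitem{Ma} J.~N.~Mather, {\em The vanishing of the homology of certain groups of homeomorphisms.} Topology 10 (1971), 297--298.

\bibitem{Mi} J.~Milnor, {\em On the homology of Lie groups made discrete.} Comment. Math. Helv. 58 (1983), 72--85.

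\bibitem{Mo} S.~Morita, {\em Discontinuous invariants of foliations.} Foliations (Tokyo, 1983), Adv. Stud. Pure Math. 5, 1985, 169--193.

\bibitem{O} D.~V.~Osipov, {\em Formal Bott-Thurston cocycle and part of a formal Riemann-Roch theorem.} arXiv:2211.15932.

\bibitem{Se} G.~Segal, {\em Classifying spaces related to foliations.} Topology 17 (1978), 367--382.

\bibitem{Sh} E.~T.~Shavgulidze, {\em Quasi-invariant measures on groups of diffeomorphisms.} Proc. Steklov Inst. Math. 217 (1997), 181--202.

\bibitem{St} J.~D.~Stasheff, {\em Continuous cohomology of groups and classifying spaces.} Bull. Amer. Math. Soc. 84 (1978), 513--530.

\bibitem{Ta} M.~E.~Taylor, {\em Partial differential equations III. Nonlinear equations.} Springer, New York, 1996.

\bibitem{Th} W.~Thurston, {\em Noncobordant foliations of $S^3$.} Bull. Amer. Math. Soc. 78 (1972), 511--514.

\bibitem{Tr} F.~Tr\`eves, {\em Topological vector spaces, distributions and kernels.} Academic Press, New York, 1967.

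\bibitem{WW} F.~Wagemann, C.~Wockel, {\em A cocycle model for topological and Lie group cohomology.} Trans. Amer. Math. Soc. 367 (2015), 1871--1909.

\bibitem{Wi} D.~Wigner, {\em Algebraic cohomology of topological groups.} Trans. Amer. Math. Soc. 178 (1973), 83--93.

\bibitem{vE} {\em The van Est isomorphism for diffeomorphism groups as homotopy descent.} Preprint, arXiv:2612.10479.

\end{thebibliography}

\end{document}
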